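# Mixing time and spectral gap of the asymmetric exclusion process on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the asymmetric simple exclusion process (ASEP) with $k$ particles on a circle of length $N$ has mixing time of order $N^2/\sqrt{\min(k,N-k)}$ and no cutoff, for every fixed asymmetry. This settles a conjecture of Lacoin and Peres, previously known in the totally asymmetric case. We show that the inverse spectral gap has the same order, and that any two configurations coalesce under the basic coupling on this time scale. We deduce the order of the spectral gap of every multi-type ASEP on the circle, and that the process with $N$ distinct types mixes in time of order $N^2$.

## 1. Introduction

Fix $q\in[0,1)$ and let $N\ge3$. A configuration is an $N$-periodic map $\eta:\mathbb Z\to\{0,1\}$, and $|\eta|$ is its number of particles per period. Let $\Omega_{N,k}=\{\eta:|\eta|=k\}$ and let $\mu$ be the uniform measure on it.

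Bond $x$ is the pair $\{x,x+1\}$, taken modulo $N$. Each bond is *updated* at the times of an independent Poisson process of rate $1+q$. Each update carries an independent coin, which shows *right* with probability $1/(1+q)$ and *left* otherwise. A right update puts the two values on the bond in increasing order, and a left update puts them in decreasing order. Thus particles jump right at rate $1$ and left at rate $q$, and $\mu$ is stationary. The *basic coupling* uses the same updates for all initial conditions. All processes below are coupled in this way.

Let $L$ be the generator on $\Omega_{N,k}$ and $P_t=e^{tL}$. Set
$$d(t)=\max_\eta\|P_t(\eta,\cdot)-\mu\|_{\rm TV},\qquad t_{\rm mix}(\varepsilon)=\inf\{t:d(t)\le\varepsilon\},$$
$$\gamma=\min\{-\operatorname{Re}\lambda:\ \lambda\ne0\text{ an eigenvalue of }L\},\qquad T=T_{N,k}=\frac{N^2}{\sqrt{\min(k,N-k)}}.$$

### Previous results

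For $q=0$, Schmid and Sly [SS] proved that $t_{\rm mix}(\varepsilon)$ has order $T$ and that there is no cutoff. They also showed that two configurations differing at exactly two sites coalesce in time $O(T)$. Their proof uses last passage percolation, which is not available for $q>0$. The mixing statement for $q>0$ is [SS, Conjecture 1.3]. It is attributed there to Lacoin, and to Peres for $k=N/2$. Aggarwal, Corwin and Schmid [ACS] recently found the scaling limit of the periodic ASEP height function, and list the conjecture as a further direction.

For $q>0$, Fill [F] proved $t_{\rm mix}=O(N^3)$. The logarithmic Sobolev inequality for symmetric exclusion [LY] improves this to $O(N^2\log N)$ by the standard entropy argument. I know of no earlier bound of order $o(N^2)$.

Bethe ansatz calculations [GS, K, GM] give a gap of order $N^{-3/2}$ at positive density; see [AKSS] for several types. These calculations rest on an identification of the Bethe roots of the first excited state.

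### New results

Throughout, $c,C>0$ and the constants in $O(\cdot)$ depend only on $q$, unless another dependence is indicated.

**Theorem 1.** *Let $N\ge3$, $1\le k\le N-1$ and $t\ge0$.*

(a) *For all $\eta_0,\eta_0'\in\Omega_{N,k}$, we have $\mathbb P(\eta_t\ne\eta'_t)\le2e^{-ct/T}$.*

(b) *$c/T\le\gamma\le C/T$.*

(c) *$\frac12e^{-Ct/T}\le d(t)\le 2e^{-ct/T}$.*

(d) *For every $\varepsilon>0$ there are $\delta>0$ and $N_0$, depending only on $\varepsilon$ and $q$, such that $d(\delta T)\ge1-\varepsilon$ whenever $N\ge N_0$.*

By (c) and (d), $t_{\rm mix}(\varepsilon)$ has order $T$ for every $\varepsilon\in(0,1)$. By (c), $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1/2)\ge c\log(1/(2\varepsilon))$, so there is no cutoff. This proves the conjecture in full. To my knowledge, (a) for arbitrary pairs and (b) as a theorem are new even for $q=0$.

The same update rule defines the multi-type ASEP, with values in $\{1,\dots,s\}$. Suppose that $s\ge 2$ and that each type is present. Let $k_i$ be the number of particles of type greater than $i$, and put $T_*=\max_{1\le i<s}T_{N,k_i}$.

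**Theorem 2.** *The multi-type ASEP satisfies*
$$\frac c{T_*}\le\gamma\le\frac C{T_*},\qquad \tfrac12e^{-Ct/T_*}\le d(t)\le2\sum_{i=1}^{s-1}e^{-ct/T_{N,k_i}},$$
*where $d(t)$ is the worst-case distance to its stationary law. For bounded $s$ the mixing time has order $T_*$. For $s=N$ it has order $N^2$. In neither case is there cutoff.*

The main step compares systems with different numbers of particles.

**Theorem 3.** *Suppose $|\eta_0|-|\xi_0|=m\ge0$, and let $\sigma=\inf\{t:\xi_t\le\eta_t\}$. Then $\mathbb E\sigma\le CN^2/(m+1)$.*

### Method

Borodin and Bufetov [BB, Proposition 2.3] observed that in the multi-type TASEP the *leaders*, that is, the rightmost particles above given type cutoffs, move as an autonomous system of few particles, however many particles lie behind them.

We apply this idea to the cloud of sites where $\xi_t>\eta_t$. Its leader is controlled by a single second class particle of $\eta$. Its last member is controlled by a single second class particle of $\xi$, which is faster. So the cloud must disappear, and no union bound over its members is needed. For $q>0$ the control holds up to a geometric lag, as in the label argument of Balázs and Seppäläinen [BS]. We show that it survives annihilations in the cloud.

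Theorem 3 traps any two configurations between stationary processes with $k\pm m$ particles, where $m\asymp\sqrt k$. With positive probability these agree on half of the circle (Section 5). A second argument about extreme discrepancies (Section 4) then spreads the agreement over the whole circle. The lower bounds come from an operator that commutes with $L$.

The map $\eta^\dagger(x)=1-\eta(-x)$ preserves the basic coupling and exchanges $k$ with $N-k$. So in proving Theorem 1 we may assume $k\le N/2$. We write $\operatorname{osc}f=\max f-\min f$ and use $0^0=1$.

## 2. A duality and the speed of a second class particle

### Height functions

A height function of $\eta\in\Omega_{N,k}$ is a map $h:\mathbb Z\to\mathbb Z$ with $h(x-1)-h(x)=\eta(x)$. A right update of bond $x$ replaces $h(x)$ by $\min\{h(x-1),h(x+1)+1\}$. A left update replaces it by $\max\{h(x-1)-1,h(x+1)\}$. Denote the results by $h^{x+}$ and $h^{x-}$.

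These maps are monotone and commute with adding constants. Hence, for two height functions with the same $k$, $\max(h_t-h_t')$ is nonincreasing in $t$ and $\min(h_t-h'_t)$ is nondecreasing. The basic coupling also preserves the sitewise order of configurations.

We write $L$ also for the generator on height functions, and $L^*$ for the generator with the rates $1$ and $q$ exchanged. Let $\chi(\eta)$ be the number of bonds with pattern $10$. It equals the number with pattern $01$, so $L^*$ is the adjoint of $L$ in $L^2(\mu)$. We have $\mu(\chi)=k(N-k)/(N-1)$.

Put $\rho=k/N$ and
$$\bar h=\frac1N\sum_{x=1}^N\big(h(x)+\rho x\big),\qquad \hat\eta(x)=h(x)+\rho x-\bar h .$$
The function $\hat\eta$ is periodic, has mean zero, and depends only on $\eta$.

We use two standard facts about $\eta\sim\mu$ when $k\le 2N/3$:
$$\mathbb E\|\hat\eta\|_\infty^4\le Ck^2,\qquad \frac{\hat\eta(\lfloor N\,\cdot\rfloor)}{\sqrt{k(1-\rho)}}\Rightarrow B-\int_0^1B\quad\text{as }k\to\infty. \tag{2.1}$$
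Here $B$ is a Brownian bridge, and the convergence is in the uniform norm along any sequence $N=N(k)$ [Bi, Theorem 24.1]. The moment bound follows from Doob's inequality for the martingale $(N-x)^{-1}\sum_{y=1}^x(\eta(y)-\rho)$ on each half of the circle, together with Hoeffding's comparison with sampling with replacement.

### The soft minimum

Let $h,g$ be height functions of $\eta,\zeta\in\Omega_{N,k}$, and let $w=h-g$. Let $G_1,\dots,G_N$ be independent with $\mathbb P(G_x\ge n)=q^n$ for $n\ge0$. Define
$$\operatorname{smin}w=\min_{1\le x\le N}\big(w(x)-G_x\mathbf 1\{w(x)<w(x-1)\}\big),\qquad F(h,g)=\mathbb E\operatorname{smin}(h-g).$$
Since $w$ has at most $k$ down-steps per period,
$$F(h,g)=\min(h-g)+O(\log(k+1)). \tag{2.2}$$

Let $a,b$ be the matrices indexed by $\mathbb Z_{\ge0}$ whose nonzero entries are $a_{n,n-1}=1-q^n$ and $b_{n,n+1}=1$. The products $ab$ and $ba$ are diagonal, and
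$$(ab)_{nn}=1-q^n,\qquad (ba)_{nn}=1-q^{n+1},\qquad ba-qab=1-q. \tag{2.3}$$
Set $U_{00}=U_{11}=1$, $U_{10}=a$ and $U_{01}=b$, and let entries with a negative index be zero. Then
$$H(h,g):=\mathbb P(\operatorname{smin}w\ge0)=\prod_{x=1}^N\big(U_{\eta(x)\zeta(x)}\big)_{w(x-1),w(x)}. \tag{2.4}$$

The next lemma is a periodic version of a duality of Bufetov and Dordzhiev [BD]. Its consequence (2.6) is a form of the matrix ansatz of Derrida and Mallick [DM].

**Lemma 2.1.** *$L_hF(h,g)=L_g^*F(h,g)$, where the subscript indicates the variable acted on.*

*Proof.* We have $F(h,g)=\sum_{n\in\mathbb Z}(H(h-n,g)-\mathbf 1_{n\le0})$, so it suffices to treat $H$. Because the patterns $10$ and $01$ occur equally often, $L_hH-L_g^*H=\sum_{x=1}^N\Delta_x$, where
$$\begin{aligned}\Delta_x={}&(\eta(x)-\eta(x+1))\big[H(h^{x+},g)-qH(h^{x-},g)\big]\\&+(\zeta(x)-\zeta(x+1))\big[H(h,g^{x-})-qH(h,g^{x+})\big].\end{aligned}$$
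We claim that
$$\Delta_x=(1-q)\big(\eta(x)+\zeta(x)-\eta(x+1)-\zeta(x+1)\big)H(h,g),$$
which sums to zero over $x$.

Only the factors $x$ and $x+1$ of (2.4) are affected by updating bond $x$. If one configuration is constant on the bond, updating the other does not change $H$, and the claim follows. Otherwise we omit the unaffected factors and write each bracket as a diagonal matrix, evaluated at $w(x-1)=w(x+1)$.

If $\eta$ and $\zeta$ have the same pattern, the brackets are $ba-q$ and $1-qab$ in some order. Their sum is $2(1-q)$ by (2.3), as required. If the patterns are opposite, the brackets are equal and their prefactors cancel. ∎

Define
$$\kappa(\eta,\zeta)=\bar h-\bar g-F(h,g)=\max(\hat\zeta-\hat\eta)+O(\log(k+1)). \tag{2.5}$$
This depends only on $\eta$ and $\zeta$. Put
$$\varphi(\eta)=\mu(\kappa(\eta,\cdot)),\qquad\varphi^*(\zeta)=\mu(\kappa(\cdot,\zeta)),\qquad j_k=\frac{(1-q)k(N-k)}{N(N-1)},\qquad \psi=\frac{1-q}N\chi-j_k .$$
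Then $\mu(\psi)=0$. Since $L\bar h=-L^*\bar h=(1-q)\chi/N$, Lemma 2.1 gives the first identity below, and averaging it gives the second:
$$L_\eta\kappa-L^*_\zeta\kappa=\psi(\eta)-\psi(\zeta),\qquad L\varphi=L^*\varphi^*=\psi. \tag{2.6}$$
Therefore, with $\Phi(h)=\bar h-\varphi(\eta)$,
$$\Phi(h_t)-j_kt\quad\text{is a martingale.} \tag{2.7}$$

We need two other expressions for $\Phi$. Let $\zeta\sim\mu$. By (2.2),
$$\Phi(h)=\mathbb E\min_x\big(h(x)+\rho x-\hat\zeta(x)\big)+O(\log(k+1)). \tag{2.8}$$
Call $w(0)-\operatorname{smin}w$ the *depth*, and let $u(\eta)$ be its expectation over $\zeta$ and the $G_x$. Rotation invariance gives $\mathbb E\hat\zeta(0)=0$, so
$$u(\eta)=\varphi(\eta)+\hat\eta(0),\qquad \Phi(h)=h(0)-u(\eta). \tag{2.9}$$

### One second class particle

Let $\delta_X$ be the indicator of $X+N\mathbb Z$. If $\eta_0(X_0)=0$, the process started from $\eta_0+\delta_{X_0}$ equals $\eta_t+\delta_{X_t}$ for a nearest-neighbour path $X_t$ in $\mathbb Z$. This path is the second class particle.

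**Lemma 2.2.** *Let $|\eta_0|=k\in\{0,\dots,N-1\}$. For every bounded stopping time $\tau$,*
$$\mathbb E[X_\tau-X_0]=v_k\,\mathbb E\tau+O(N),\qquad v_k=(1-q)\frac{N-2k-1}{N-1}.$$

*Proof.* We first show that $|u(\eta+\delta_X)-u(\eta)|\le C$. Take $1\le X\le N$. Obtain a uniform element of $\Omega_{N,k+1}$ by adding a particle to $\zeta$ at a uniformly chosen hole $y$. Adding both particles changes $w-w(0)$ by at most $1$ at each point, and it changes the set of down-steps only at $X$ and $y$. So the depth changes by at most $1+G_X+G_y$, which has bounded mean.

The height function of $\eta_t+\delta_{X_t}$ can be taken to be $h'_t(x)=h_t(x)+\lceil(X_t-x)/N\rceil$. By (2.9), $\Phi(h'_t)-\Phi(h_t)=X_t/N+O(1)$. Now apply optional stopping to (2.7) and use $N(j_{k+1}-j_k)=v_k$. ∎

## 3. The leader of the defects

For a coupled pair of processes, call an update *hidden* if each of the two configurations is constant on the updated bond. A hidden update changes nothing, whatever its coin shows.

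Let $\mathcal G$ be generated by the times and bonds of all updates and by the coins of the updates that are not hidden. Both trajectories, with their height functions, are $\mathcal G$-measurable. Given $\mathcal G$, the hidden coins are independent and have their original law. To see this, give each update two coins and use the second exactly when the update is hidden.

In the setting of Theorem 3, call $x\in\mathbb Z$ a *defect* if $\eta_t(x)=0$ and $\xi_t(x)=1$. Defects are never created. They move by nearest-neighbour steps and keep their order. A defect dies when a bond joining it to a site with $\eta=1$, $\xi=0$ is updated. For $t<\sigma$ the set of defects is nonempty and periodic, so consecutive defects are at distance at most $N$.

Assume $\sigma>0$ and fix an initial defect $z$. Call *red* the defects that start at sites $\le z$, and let $Z_t$ be their leader, the rightmost surviving red defect. Let $X_t$ be the second class particle for $\eta_t$ with $X_0=z$.

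**Lemma 3.1.** *For every $\mathcal G$-measurable time $s<\sigma$,*
$$\mathbb E\big[(Z_s-X_s)^+\mid\mathcal G\big]\le\frac{Nq}{1-q}.$$

*Proof.* Condition on $\mathcal G$. At each time, rank the surviving red defects $0,1,2,\dots$ from right to left. We define an auxiliary rank $r_t$.

Choose $r_0$ independently with $\mathbb P(r_0=i)=(1-q)q^i$. Suppose an updated bond joins the red defects of ranks $i+1$ and $i$, and $r\in\{i,i+1\}$. Then set $r=i$ if the coin shows right, and $r=i+1$ if it shows left. In all other cases, including deaths of defects, leave $r$ unchanged.

These updates are hidden, and each divides the mass of $\{i,i+1\}$ in the ratio $1:q$. Different translates of the bond involve disjoint pairs of ranks. So, given $\mathcal G$, the rank $r_t$ has the same geometric law at all times.

Let $W_t$ be the position of the red defect of rank $r_t$. Then $W_t\ge Z_t-Nr_t$, and it suffices to prove $X_t\ge W_t$ for $t<\sigma$. This holds at time $0$.

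An update acts separately on the disjoint translates of a bond, and neither $X$ nor any defect enters or leaves such a translate. Deaths can only move $W$ to the left. If the defect at $W$ itself dies, $W$ moves to the left of its bond. So the inequality can first fail only if $X$ and $W$ lie in the same updated bond $\{x,x+1\}$, no death occurs, and afterwards $X=x$ and $W=x+1$.

Both $X$ and $W$ sit on holes of $\eta$, so in that event $\eta$ vanishes on the bond. Since $X$ ends at $x$, the coin shows left. There are three cases.

- The bond contains one defect. Then the update puts that defect at $x$.
- It contains two red defects. Then the rule for $r$ selects the one at $x$.
- It contains a red defect and a non-red one. Then the red one is at $x$.

In each case $W=x$, a contradiction. ∎

*Proof of Theorem 3.* Let $Y_t$ be the second class particle for the process started from $\xi_0-\delta_z$, with $Y_0=z$. Let $Z'_t$ be the leftmost survivor among the defects that start at sites $\ge z$. Lemma 3.1, applied to the pair $(\xi^\dagger,\eta^\dagger)$, gives
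$$\mathbb E[(Y_s-Z'_s)^+\mid\mathcal G]\le Nq/(1-q).$$
The defect at $Z_s+N$ is not red, so $Z'_s\le Z_s+N$.

Let $\tau=t\wedge\sigma$, and let $s$ be the last update time strictly before $\tau$, or $0$ if there is none. Each of $X$ and $Y$ moves by at most $1$ between $s$ and $\tau$. Hence $\mathbb E[Y_\tau-X_\tau]\le CN$. On the other hand, Lemma 2.2 gives
$$\mathbb E[Y_\tau-X_\tau]=\big(v_{|\xi_0|-1}-v_{|\eta_0|}\big)\mathbb E\tau+O(N)=\frac{2(1-q)(m+1)}{N-1}\,\mathbb E\tau+O(N).$$
So $\mathbb E\tau\le CN^2/(m+1)$. Let $t\to\infty$. ∎

**Corollary 3.2.** *For height functions $h,h'$ with $k$ particles, $1\le m\le k$ and $t>0$,*
$$\mathbb P\big(\operatorname{osc}(h_t-h_t')>m\big)\le\frac{CN^2}{mt}.$$

*Proof.* Run a third process with $k-m$ particles. Once both configurations dominate it, $h_t-h'_t$ has at most $m$ down-steps per period. Apply Theorem 3 and Markov's inequality. ∎

## 4. The minimum of two height functions

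For $q=0$ the dynamics commutes with taking minima. For $q>0$ it does not, but the following substitute suffices. Call a periodic function *unimodal* if, over a suitable period, it is first nondecreasing and then nonincreasing. Let $c_q=\prod_{i\ge1}(1-q^i)>0$.

**Lemma 4.1.** *Let $h^1,h^2$ be height functions with $k$ particles such that $D=h^1-h^2$ is unimodal. Let $h_t^0$ be the process started from $h^0=\min(h^1,h^2)$. Then*
$$\mathbb P(h_t^0=h_t^1)\ge c_q^2\,\mathbb P(h_t^1<h_t^2\text{ everywhere}).$$

*Proof.* Write $D_s=h^1_s-h^2_s$. Condition on the $\sigma$-field $\mathcal G$ of the pair $(\eta^1,\eta^2)$, and work on the event $\max D_t<0$. If $\max D\le0$, then $h^0=h^1$ and there is nothing to prove. Otherwise let $\theta\le t$ be the first time at which $\max D_s=0$. By monotonicity, $\min D_s<0$ for all $s\le\theta$. It suffices to show that $h^0_\theta=h^1_\theta$ with conditional probability at least $c_q^2$.

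*Steps and levels.* The sites where $\eta^1\ne\eta^2$ are the steps of $D$. Up-steps have $(\eta^1,\eta^2)=(0,1)$ and down-steps have $(1,0)$. A step between the values $\ell-1$ and $\ell$ has *level* $\ell$.

Steps keep their order and are never created, and two adjacent opposite steps annihilate when their bond is updated. So $D_s$ stays unimodal, and each level present has one up-step and one down-step per period. An annihilation up to time $\theta$ removes either the top level, which is positive, or the bottom level, which is negative.

*Marks.* Say that $\eta^0$ is *aligned* if it agrees with $\eta^1$ and $\eta^2$ wherever these agree with each other. In that case, mark each step with the index $i\in\{1,2\}$ for which $\eta^0=\eta^i$ at that site. Reading the marks in order of increasing level gives two words, one for up-steps and one for down-steps. Initially $\eta^0$ is aligned and both words equal $1\cdots12\cdots2$, with the letters $2$ at the positive levels.

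While $\eta^0$ is aligned, an update acts as follows.

- If the bond contains at most one step, alignment and both words are preserved.
- If it contains two steps of the same kind, the update is hidden and alignment is preserved. A right coin puts the two corresponding letters in increasing order, and a left coin puts them in decreasing order. Indeed, among up-steps the particles of $\eta^0$ carry mark $2$ and the level increases to the right. Among down-steps they carry mark $1$ and the level decreases to the right.
- If the update is an annihilation, call it *good* if it removes two marks $2$ at the top or two marks $1$ at the bottom. A good annihilation preserves alignment, because $\eta^0$ agrees with a single $\eta^i$ on the whole bond.

Suppose that all annihilations up to time $\theta$ are good. Then no mark $2$ remains at time $\theta$, so $\eta^0_\theta=\eta^1_\theta$.

The heights agree too. The function $h_s^1-h_s^0$ is constant on the plateau $\{D_s=\min D_s\}$, and initially this constant is $0$. An update that is not a bottom annihilation leaves some point of the plateau untouched. In a good bottom annihilation, $h^1-h^0$ vanishes at the two neighbouring points, and these belong to the new plateau. So the constant remains $0$, and $h^0_\theta=h^1_\theta$.

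*Probability that all annihilations are good.* Given $\mathcal G$, each word undergoes a fixed schedule of random adjacent sortings and deletions of end letters. The two words use disjoint sets of hidden coins. Say that a word *succeeds* if every deletion up to time $\theta$ removes a $2$ at the top or a $1$ at the bottom. We must show that each word succeeds with probability at least $c_q$.

Let $\operatorname{inv}(\omega)$ be the number of pairs of letters of $\omega$ in which a $2$ lies below a $1$. Start instead from a random rearrangement $\omega$ of the initial word, with law $q^{\operatorname{inv}(\omega)}/\mathcal Z$. Here $\mathcal Z$ is the generating function of partitions in a rectangle, so $\mathcal Z\le1/c_q$.

A random sorting preserves the weights $q^{\operatorname{inv}}$. Deleting a top $2$ or a bottom $1$ does not change $\operatorname{inv}$. By induction, the probability that no failure has occurred and the current word is $\omega$ equals $q^{\operatorname{inv}(\omega)}/\mathcal Z$, for every $\omega$ with the appropriate numbers of letters. At time $\theta$ the only such word is $1\cdots1$. So the success probability is $1/\mathcal Z\ge c_q$.

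Finally, order words by the number of letters $2$ above each level. Sortings preserve this order. If a deletion is successful for one word, it is successful for every larger word, and the order persists afterwards. The actual initial word is maximal, so it succeeds with probability at least $c_q$. ∎

## 5. A stationary pair that agrees on half of the circle

We use the matrix product measure of [DJLS] and its queueing interpretation, due to Martin [M]. We include the short derivation.

**Lemma 5.1.** *There are $p>0$ and $k_0$ with the following property. For $k_0\le k\le N/2$ and $1\le m\le\sqrt k$, the basic coupling has a stationary law on pairs $\xi^-\le\xi^+$ with $|\xi^\pm|=k\pm m$ under which*
$$\mathbb P\big(\xi^-=\xi^+\text{ on }[N/4,3N/4]\big)\ge p.$$

*Proof.* Encode the pair by $\omega=\xi^-+\xi^+\in\{0,1,2\}^N$. Let $A=\operatorname{diag}(q^n)_{n\ge0}$, so that $bA=qAb$ and $Aa=qaA$. Put $M_0=1+a$, $M_1=A$ and $M_2=1+b$. Give $\omega$ the weight $\operatorname{tr}(M_{\omega_1}\cdots M_{\omega_N})$, which is finite because it contains a factor $A$. For $i>j$,
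$$M_iM_j-qM_jM_i=(1-q)\big((i-1)M_j-(j-1)M_i\big).$$
Thus the net flow of weight into $\omega$ through bond $x$ is obtained by replacing $M_{\omega_x}M_{\omega_{x+1}}$ in the trace by
$$(1-q)\big((\omega_{x+1}-1)M_{\omega_x}-(\omega_x-1)M_{\omega_{x+1}}\big).$$
These flows telescope around the circle, so the weights are stationary.

Expand each $M_i$ into its summands, and label the summand chosen at $x$ by $(\alpha_x,\beta_x)$ as follows:

| summand | $1$ in $M_0$ | $1$ in $M_2$ | $b$ | $a$ or $A$ |
|---|---|---|---|---|
| label | $(0,0)$ | $(1,1)$ | $(1,0)$ | $(0,1)$ |

A term has nonzero trace only if it has equally many factors $a$ and $b$. So $|\alpha|=k-m$ and $|\beta|=k+m$. The total weight of a given $(\alpha,\beta)$ is the trace of a word in $b$ and $S=a+A$ that has $2m$ more letters $S$ than $b$.

Every such word has trace $\operatorname{tr}S^{2m}=(1-q^{2m})^{-1}$. To prove this, induct on the number of letters $b$, and let $f(V)=\operatorname{tr}V-\operatorname{tr}S^{2m}$. The relation $bS-qSb=1-q$ and the induction hypothesis give $f(bSV')=qf(SbV')$. Every word containing $b$ has a rotation that starts with $bS$. Hence $\max|f|\le q\max|f|$ over words of the given length, and $f=0$.

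Thus $\alpha$ and $\beta$ are independent and uniform. Now expand the trace further as a sum over closed paths $n_0,\dots,n_N=n_0$ in $\mathbb Z_{\ge0}$. Every path of positive weight satisfies
$$n_x\ge\sum_{y=1}^x(\alpha_y-\beta_y).$$
The mean of the right side is at least $-2\sqrt k$. By (2.1), there is $p>0$ such that, for large $k$, with probability at least $2p$ the right side is at least $\sqrt k$ throughout $[N/4,3N/4]$.

The matrices $b$ and $S$ are stochastic. So, given $(\alpha,\beta)$, the probability that $\omega_x=1$ and $n_x=n$ is at most $q^n$, and it vanishes unless $\beta_x=1$. The probability that some site has $\omega_x=1$ and $n_x\ge\sqrt k$ is therefore at most $2kq^{\sqrt k}/(1-q)$. This is at most $p$ for large $k$, and the lemma follows. ∎

## 6. Proof of Theorem 1(a)

Let $k\le N/2$. By the Markov property, it suffices to show that any two configurations coalesce by time $CT$ with probability at least $c$. For bounded $k$ this follows from Theorem 3 with $m=0$. So assume that $k$ is large.

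**Constants.** Take $p$ from Lemma 5.1. By (2.1), choose $R$ so that a uniform configuration $\xi$ with at most $k$ particles satisfies $\mathbb P(\operatorname{osc}\hat\xi>R\sqrt k)\le p/4$. Let $I$ be the arc $[3N/8,5N/8]$. By (2.1) again, there is $p_1\in(0,1)$ such that, for $\zeta\sim\mu$ and large $k$,
$$\mathbb P\Big(\max_I\hat\zeta\ge\max_{I^c}\hat\zeta+(R+3)\sqrt k\Big)\ge p_1. \tag{6.1}$$
Set $n=\lfloor\sqrt k\rfloor$ and $m=\lfloor p_1n/4\rfloor$.

**Step 1: agreement on an arc.** Run the stationary pair of Lemma 5.1 together with $\eta_t$ and $\eta'_t$. Its marginal $\xi^-$ is uniform. By Theorem 3 there is a time $t_1=C_1T$ at which, with probability at least $p/2$,
$$\xi^-\le\eta,\eta'\le\xi^+,\qquad \xi^-=\xi^+\text{ on }[N/4,3N/4],\qquad\operatorname{osc}\hat\xi^-\le R\sqrt k.$$
Fix such a state and restart time at $0$.

Let $x_0=\lceil N/4\rceil$ and $x_1=\lfloor3N/4\rfloor$. Choose height functions $h,h'$ of $\eta,\eta'$ that agree on $[x_0,x_1]$. Then $\operatorname{osc}(h-h')\le m$. Let $h^0=\min(h,h')$, with configuration $\eta^0$. Since $\operatorname{osc}(\hat\eta-\hat\xi^-)\le m$ and $\operatorname{osc}(h^0-h)\le m$, we have
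$$\operatorname{osc}\hat\eta^0\le(R+2)\sqrt k. \tag{6.2}$$

**Step 2: two comparison functions.** Define $h^1$ and $h^2$ by
$$\begin{aligned}h^1(x)&=\min\{h^0(x)+m,\ h^0(x_1),\ h^0(x_0+N)+x_0+N-x\}&&\text{on }[x_1,x_0+N],\\ h^2(x)&=\min\{h^0(x)+n,\ h^0(x_0),\ h^0(x_1)+x_1-x\}&&\text{on }[x_0,x_1],\end{aligned}$$
with each equal to $h^0$ on the complementary arc. These are height functions, and
$$\min(h^1,h^2)=h^0\le h,h'\le h^1. \tag{6.3}$$

On $[x_0,x_1]$, the difference $h^2(x)-h^0(x)$ is the minimum of $n$, the number of particles of $\eta^0$ in $(x_0,x]$, and the number of its holes in $(x,x_1]$. So it first rises and then falls. The same holds for $h^1-h^0$ on the other arc. Hence $h^1-h^2$ is unimodal. By (6.2), both counts are at least $k/8-O(\sqrt k)$ when $x\in I$. So $h^2=h^0+n$ on $I$.

**Step 3: $h^1$ falls below $h^2$.** On the event in (6.1), the bound (6.2) shows that the function $h^0(x)+\rho x-\hat\zeta(x)$ exceeds its global minimum by at least $n$ everywhere outside $I$. Replacing $h^0$ by $h^2$ then raises the minimum by $n$, and it never lowers it. Replacing $h^0$ by $h^1$ raises the minimum by at most $m$. By (2.8),
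$$\Phi(h^2)-\Phi(h^1)\ge\tfrac34p_1n-C\log k.$$
By (2.7), $\Phi(h_t^2)-\Phi(h^1_t)$ is a martingale. Using (2.8) again, we get for every $t$
$$\mathbb E\max(h_t^2-h^1_t)\ge\tfrac34p_1n-C\log k.$$

Monotonicity gives $-m\le h_t^2-h_t^1\le n$. By Corollary 3.2, at a suitable time $t_2=C_2T$,
$$\mathbb E\operatorname{osc}(h^2_{t_2}-h^1_{t_2})\le m+2n\frac{CN^2}{mt_2}\le\tfrac38p_1n.$$
Hence $\mathbb E\min(h^2_{t_2}-h^1_{t_2})\ge p_1n/4$ for large $k$. This minimum is at most $n$, so it is positive with probability at least $p_1/4$.

By Lemma 4.1, $h^0_{t_2}=h^1_{t_2}$ with probability at least $c_q^2p_1/4$. On this event, (6.3) and monotonicity give $h_{t_2}=h'_{t_2}$. So the original processes coalesce by time $(C_1+C_2)T$ with probability at least $c_q^2pp_1/8$. ∎

## 7. The Dirichlet form of $\varphi$

For a bond $x$ on which $\eta$ has pattern $10$, let $\nabla_xf(\eta)$ be the change in $f$ when that particle jumps right. The Dirichlet form is
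$$\mathcal E(f)=-\operatorname{Re}\langle f,Lf\rangle_\mu=\frac{1+q}2\,\mu\Big(\sum_{x:\,10}|\nabla_xf|^2\Big).$$

**Lemma 7.1.** *For $1\le k\le N/2$, we have $\mathcal E(\varphi)=\mathcal E(\varphi^*)\le Ck^{3/2}/N^2$.*

This is essentially the diffusion constant computed in [DM]. We give a proof.

*Proof.* Reflection of the circle conjugates $L$ to $L^*$ and preserves $\psi$. By (2.6) and irreducibility, it maps $\varphi$ to $\varphi^*$ up to a constant. This gives the equality.

Let $e_{N,k}=\mu(\varphi)=\mu(u)$ and $\varphi_0=\mu(\varphi\chi)/\mu(\chi)$. By rotation invariance, $\varphi_0$ is the conditional mean of $\varphi$ given that the word $\eta(1)\cdots\eta(N)$ starts with $10$. It is also the conditional mean given that the word starts with $01$. By (2.6),
$$\mathcal E(\varphi)=j_k\,(e_{N,k}-\varphi_0). \tag{7.1}$$

*Reduction to length $N-1$.* By (2.4), $\binom Nk\mathbb P(\text{depth}\le n)$ is the $(n,n)$ entry of the product with a factor $1+a$ for each particle of $\eta$ and a factor $1+b$ for each hole. By (2.3),
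$$(1+b)(1+a)-q(1+a)(1+b)=(1-q)\big[(1+a)+(1+b)\big].$$
Let $\omega$ be a word of length $N-2$ with $k-1$ ones. Summing tail probabilities over $n$ gives
$$u(01\omega)-q\,u(10\omega)=(1-q)\big[(1-\rho)\,u(1\omega)+\rho\,u(0\omega)\big], \tag{7.2}$$
where the right side refers to the circle of length $N-1$.

We average (7.2) over $\omega$, using (2.9) and the formula $\hat\eta(0)=-\frac1N\sum_{y=1}^Ny\,(\eta(y)-\rho)$ for each of the two lengths. On the shorter circle, conditioning on the first letter does not change the mean of the rotation invariant function $\varphi$. The four averages are
$$\mathbb Eu(01\omega)=\varphi_0+\tfrac12-\rho-\tfrac1{2N},\qquad \mathbb Eu(10\omega)=\varphi_0+\tfrac12-\rho+\tfrac1{2N},$$
$$\mathbb Eu(1\omega)=e_{N-1,k}+\tfrac{N-1-k}{2(N-1)},\qquad\mathbb Eu(0\omega)=e_{N-1,k-1}-\tfrac{k-1}{2(N-1)}.$$
Substituting them into (7.2) yields
$$\varphi_0=(1-\rho)e_{N-1,k}+\rho\,e_{N-1,k-1}+\frac{1+q}{2N(1-q)}. \tag{7.3}$$

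*The mean depth.* We claim that
$$e_{N,k}=\sum_{i\ge1}\frac{1+q^i}{1-q^i}\,Q_i(N,k),\qquad Q_i(N,k)=\binom N{k+i}\binom N{k-i}\Big/\binom Nk^2. \tag{7.4}$$
Deleting the flat steps of $w$ leaves a $\pm1$ bridge of some length $2r$. Each such bridge arises from $\frac{N!}{(2r)!(k-r)!(N-k-r)!}$ pairs $(\eta,\zeta)$. Counting pairs of sets of sizes $k+i$ and $k-i$ by their symmetric difference gives
$$\sum_r\frac{N!}{(2r)!(k-r)!(N-k-r)!}\binom{2r}{r+i}=\binom N{k+i}\binom N{k-i}.$$
So it suffices to show that the expected depths of all bridges of length $2r$ sum to $\sum_{i\ge1}\frac{1+q^i}{1-q^i}\binom{2r}{r+i}$. For $q=0$ this is the reflection principle.

Let $d_r$ be the excess of this sum of expected depths over its value at $q=0$. Let $J_{q,\ell}$ be the upper left $\ell\times\ell$ block of $a+b$. By (2.4) and monotone convergence,
$$d_r=\lim_{\ell\to\infty}\big(\operatorname{tr}J_{0,\ell}^{2r}-\operatorname{tr}J_{q,\ell}^{2r}\big).$$
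The determinants $p_\ell=\det(1-zJ_{q,\ell})$ satisfy $p_0=p_1=1$ and $p_{\ell+1}=p_\ell-z^2(1-q^\ell)p_{\ell-1}$. With $z^2=s/(1+s)^2$ this is the Rogers–Szegő recurrence. Therefore, coefficientwise,
$$(1+s)^\ell p_\ell=\sum_i\binom\ell i_qs^i\ \longrightarrow\ \prod_{n\ge0}(1-q^ns)^{-1}.$$
Taking logarithms and subtracting the case $q=0$ gives
$$\sum_{r\ge1}\frac{d_r}{2r}z^{2r}=\sum_{i\ge1}\frac{q^i}{1-q^i}\,\frac{s^i}i.$$
By Lagrange inversion, the coefficient of $z^{2r}$ in $s^i$ is $\frac ir\binom{2r}{r+i}$. So $d_r=\sum_i\frac{2q^i}{1-q^i}\binom{2r}{r+i}$, which proves (7.4).

*Conclusion.* Write $Q_i=Q_i(N,k)$. Then
$$Q_i(N-1,k)=Q_i\Big(1-\frac{i^2}{(N-k)^2}\Big),\qquad Q_i(N-1,k-1)=Q_i\Big(1-\frac{i^2}{k^2}\Big).$$
For $i\le k$ we have $Q_i\le\prod_{l=1}^i\frac{k-l+1}{k+l}\le e^{-i^2/(2k)}$, and $Q_i=0$ for $i>k$. Combining (7.1), (7.3) and (7.4),
$$\mathcal E(\varphi)\le\frac{1-q}{N(N-1)}\sum_{i\ge1}i^2\,\frac{1+q^i}{1-q^i}\,Q_i\le\frac{Ck^{3/2}}{N^2}.\qquad∎$$

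## 8. Slow relaxation when $k$ is large

Throughout this section $k\le N/2$, and norms are taken with respect to $\mu$. Define
$$\tilde\kappa(\eta,\zeta)=\kappa(\eta,\zeta)-\varphi(\eta)-\varphi^*(\zeta)+\mu(\varphi),\qquad Kf(\eta)=\mu\big(\tilde\kappa(\eta,\cdot)f\big).$$
By (2.6), $L_\eta\tilde\kappa=L^*_\zeta\tilde\kappa$. Hence $K$ commutes with $L$. Its role is analogous to that of Baxter's $Q$-operator; compare [LP].

**Lemma 8.1.** *If $\mu(f)=0$, then*
$$\|Kf\|_\infty\le C\sqrt k\,\|f\|_2,\qquad\mathcal E(Kf)\le Ck^{3/2}N^{-2}\,\|f\|_\infty^2.$$

*Proof.* By (2.5), $|\kappa(\eta,\zeta)-\max(-\hat\eta)|\le\|\hat\zeta\|_\infty+C\log(k+1)$. With (2.1), this gives $\|\tilde\kappa(\eta,\cdot)\|_2\le C\sqrt k$ uniformly in $\eta$. The first bound follows.

Let $\eta$ have pattern $10$ on bond $x$, and put $F_x(\zeta)=F(h^{x+},g)-F(h,g)$. Since $\mu(f)=0$, we have $\nabla_xKf(\eta)=-\mu(fF_x)$. Also $\mu(F_x)=1/N-\nabla_x\varphi(\eta)$.

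We compute $F_x$ from (2.4). It vanishes if $\zeta$ is constant on the bond. Pair the remaining configurations $\zeta$ by exchanging their two values on the bond. When $w(x-1)=n\ge0$, the jump changes the product of the two affected factors by $q^n$ if $\zeta$ has pattern $01$, and by $-q^{n+1}$ if it has pattern $10$. So $F_x\ge0$ on the first member of each pair, and its value on the second member is $-q$ times its value on the first. Therefore
$$|\nabla_xKf|\le\|f\|_\infty\,\mu(|F_x|)=\|f\|_\infty\,\frac{1+q}{1-q}\Big(\frac1N-\nabla_x\varphi\Big).$$
There are at most $k$ bonds with pattern $10$. So $\mathcal E(Kf)\le C\|f\|_\infty^2\,(k/N^2+\mathcal E(\varphi))$, and Lemma 7.1 applies. ∎

**Lemma 8.2.** *For all sufficiently large $k$ and all $N\ge2k$, the operator $K$ has an eigenvalue of modulus at least $c\sqrt k$.*

*Proof.* It suffices to show that along any sequence with $k\to\infty$, the spectral radius of $K/\sqrt{k(1-\rho)}$ has a positive lower limit.

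Use Skorokhod's theorem to realize the convergence in (2.1) almost surely on one probability space. By the moment bound, it also holds in $L^2$. Regard each $K$ as an integral operator on this space, which does not change its nonzero eigenvalues.

Let $\Gamma(w)=\max w-\int_0^1w$, and let $B,B'$ be independent Brownian bridges. By (2.5), $K/\sqrt{k(1-\rho)}$ converges in Hilbert–Schmidt norm to the operator $K_\infty$ whose kernel is $\Gamma(B'-B)$, centred in each variable. Nonzero eigenvalues of a compact operator persist under small perturbations in norm. So by Lidskii's theorem it suffices to prove that $\operatorname{tr}K_\infty^2>0$.

Write $\Gamma=\Gamma_e+\Gamma_o$, where $\Gamma_e=\frac12\operatorname{osc}$ is even and $\Gamma_o$ is odd. Evaluate these at the standard bridge $W=(B'-B)/\sqrt2$, and let a tilde denote centring in both $B$ and $B'$. Under exchange of $B$ and $B'$, the kernel $\tilde\Gamma_e$ is symmetric and $\tilde\Gamma_o$ is antisymmetric. Hence
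$$\tfrac12\operatorname{tr}K_\infty^2=\mathbb E\tilde\Gamma_e^2-\mathbb E\tilde\Gamma_o^2.$$

For the second term, $\mathbb E\tilde\Gamma_o^2\le\operatorname{Var}\Gamma_o=\operatorname{Var}\Gamma-\operatorname{Var}\Gamma_e$.

For the first term, conditional expectation given $B$ multiplies the norm of the $n$th Wiener chaos of $W$ by $2^{-n/2}$. The even functional $\Gamma_e$ has no first chaos component. So
$$\mathbb E\tilde\Gamma_e^2=\operatorname{Var}\Gamma_e-2\operatorname{Var}\big(\mathbb E[\Gamma_e\mid B]\big)\ge\tfrac12\operatorname{Var}\Gamma_e .$$

By Vervaat's theorem [V], $\Gamma(W)$ has the law of the area of the standard Brownian excursion, and $\operatorname{osc}W$ has the law of its maximum. The first two moments of the area are $\sqrt{\pi/8}$ and $5/12$ [J]. Those of the maximum are $\sqrt{\pi/2}$ and $\pi^2/6$ [BPY]. Therefore
$$\tfrac12\operatorname{tr}K_\infty^2\ge\frac38\Big(\frac{\pi^2}6-\frac\pi2\Big)-\Big(\frac5{12}-\frac\pi8\Big)=\frac{\pi^2-\pi}{16}-\frac5{12}>0,$$
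since $\pi^2-\pi>6.72>20/3$. ∎

**The bound $\gamma\le C/T$ for large $k$.** Let $\vartheta$ be the eigenvalue from Lemma 8.2. Its eigenspace is invariant under $L$ and consists of functions of mean zero. So it contains a function $f$ with $\|f\|_2=1$ and $Lf=\lambda f$, where $\lambda\ne0$ by irreducibility. Since $f=Kf/\vartheta$, Lemma 8.1 gives first $\|f\|_\infty\le C$, and then
$$\gamma\le-\operatorname{Re}\lambda=\mathcal E(f)=|\vartheta|^{-2}\mathcal E(Kf)\le C\sqrt k/N^2.$$

**Theorem 1(d) for large $k$.** Let $\Theta=\varphi+\varphi^*$. By (2.1) and (2.5), $\Theta(\eta)=\operatorname{osc}\hat\eta+O(\sqrt k)$ uniformly in $\eta$.

We use a forward–backward martingale decomposition in the manner of Lyons and Zheng. For the stationary process, put
$$M=\varphi(\eta_t)-\varphi(\eta_0)-\int_0^t\psi(\eta_s)\,ds,\qquad M^*=\varphi^*(\eta_0)-\varphi^*(\eta_t)-\int_0^t\psi(\eta_s)\,ds.$$
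By (2.6), these are martingale increments for the process and for its time reversal. Each has variance $2t\mathcal E(\varphi)$. Their difference is $\Theta(\eta_t)-\Theta(\eta_0)$, so Lemma 7.1 gives
$$\mathbb E\big(\Theta(\eta_t)-\Theta(\eta_0)\big)^2\le Ckt/T.$$

Given $\varepsilon$, use (2.1) to choose $\Lambda$ with $\mu(\Theta\ge\Lambda\sqrt k)\le\varepsilon/2$. By (2.1) again, $\mu(\Theta\ge(\Lambda+1)\sqrt k)\ge p_\varepsilon>0$ for $k\ge k_0(\varepsilon)$. By Chebyshev's inequality, some initial state in the latter set satisfies
$$\mathbb P\big(\Theta(\eta_t)<\Lambda\sqrt k\big)\le \frac{Ct}{p_\varepsilon T}.$$
For $t=\delta T$ with $\delta$ small, this is at most $\varepsilon/2$. Then $d(t)\ge1-\varepsilon$.

## 9. Bounded $k$, and conclusion

Fix $k$ and let $N$ be large. In the next two arguments, constants may depend on $k$.

Call a configuration *spread out* if its particles are at mutual distance at least $N/(2k)$. There are at least $cN^k$ such configurations. Let $v=1-q$, and let $S_t$ be a walk from $0$ with right rate $1$ and left rate $q$. Fix $0<\beta\le1/(5k)$. From a spread out configuration, the particles move as independent copies of $S$ until one of the displacements deviates from $vs$ by more than $\beta N$. By Doob's inequality, this happens before time $t=\delta N^2$ with probability at most $C\delta/\beta^2$.

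**Theorem 1(d).** If no such deviation occurs, $\eta_t$ lies in a deterministic set of $\mu$-measure at most $C\beta^k$, for $N$ large. Choose $\beta$ small and then $\delta$ small.

**The bound $\gamma\le C/N^2$.** Take $\beta=1/(5k)$ and $t=\delta N^2$. For $N$ large, the local limit theorem gives $\mathbb P(S_t=\lfloor vt\rfloor)\ge c/\sqrt t$ and $\max_x\mathbb P(S_{t/2}=x)\le C/\sqrt t$. So the probability of deviating during $[0,t/2]$ and ending at $\lfloor vt\rfloor$ is at most $C\delta/\sqrt t$. By time reversal, the same bound holds for $[t/2,t]$.

Let $\mathsf R$ be rotation by $\lfloor vt\rfloor$. For a sufficiently small fixed $\delta$ we obtain
$$\sum_\eta P_t(\eta,\mathsf R\eta)\ge cN^kt^{-k/2}=c\,\delta^{-k/2}\ge2.$$
Since $\mathsf R$ commutes with $L$, simultaneous triangularization and Schur's inequality give
$$1\le\sum_{\lambda\ne0}|e^{t\lambda}|\le e^{-\gamma t/3}\sum_{\eta,\zeta}P_{t/3}(\eta,\zeta)^2. \tag{9.1}$$
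It remains to bound the last sum by a constant.

The simple random walk on $(\mathbb Z/N\mathbb Z)^k$ satisfies the Nash inequality (see [DS])
$$\|f\|_2^{2+4/k}\le C\big(N^2\mathcal E(f)+\|f\|_2^2\big)\|f\|_1^{4/k}.$$
This inequality transfers to $\Omega_{N,k}$ as follows. Map $(x_1,\dots,x_k)$ to the configuration obtained by placing particle $i$, for $i=1,\dots,k$ in turn, at the first free site among $x_i,x_i+1,\dots$. This map is onto, has fibres of bounded size, and sends neighbouring points to configurations a bounded number of jumps apart. Pulling back along it changes norms by bounded factors and increases the Dirichlet form by at most a bounded factor.

Let $f_s=P_s(\eta,\cdot)/\mu$ and $y(s)=\|f_s\|_2^2$. Then $\|f_s\|_1=1$, and
$$y'=-2\mathcal E(f_s)\le-2N^{-2}\big(C^{-1}y^{1+2/k}-y\big).$$
Hence $y(\delta N^2/3)$ is bounded by a constant that does not depend on $N$ or $\eta$. The last sum in (9.1) is the average of $y(t/3)$ over $\eta$. So $\gamma\le C/N^2$.

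*Proof of Theorem 1.* Part (a) was proved in Section 6. It gives the upper bound in (c).

If $Lf=\lambda f$ with $\lambda\neq0$, then $f$ has stationary mean zero. Evaluating $P_tf$ at a maximum of $|f|$ gives
$$d(t)\ge\tfrac12e^{-\gamma t}. \tag{9.2}$$
Letting $t\to\infty$ and using the upper bound in (c), we get $\gamma\ge c/T$.

Sections 8 and 9 prove (d). They also prove $\gamma\le C/T$ for all but finitely many pairs $(N,k)$, and those pairs are absorbed into $C$. This gives (b). The lower bound in (c) then follows from (9.2). ∎

*Proof of Theorem 2.* For each $i$, the indicator of having type greater than $i$ is an ASEP with $k_i$ particles, driven by the same updates. These projections determine the multi-type configuration.

Theorem 1(a) and a union bound give uniqueness of the stationary law and the upper bound on $d(t)$. Then (9.2) gives $\gamma\ge c/T_*$. Eigenfunctions of a projection lift to the multi-type process, and projection does not increase total variation distance. So $\gamma\le C/T_*$, and the lower bounds in Theorem 1(c) and (d) hold with $T_*$ in place of $T$.

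For bounded $s$, the upper bound on $d(t)$ is at most $2se^{-ct/T_*}$. For $s=N$ we have $T_*=N^2$, and the upper bound is at most
$$4\sum_{k\ge1}e^{-c\sqrt k\,t/N^2},$$
which tends to $0$ as $t/N^2\to\infty$. In both cases the mixing time has order $T_*$, and the exponential lower bound on $d(t)$ excludes cutoff. ∎
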